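\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\title[Algebraically generated groups and expanders]{Algebraically generated groups \\ and expander graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\name}[1]{\textsc{#1}}
\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\KK}{\mathbb K}
\renewcommand{\AA}{\mathbb A}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\EE}{\mathbf E}
\newcommand{\PP}{\mathbf P}
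\newcommand{\DD}{\mathcal D}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\begin{enumerate}}
\newcommand{\ee}{\end{enumerate}}
\newcommand{\ps}{\par\smallskip}
\renewcommand{\subset}{\subseteq}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Span}{span}

\begin{document}

\begin{abstract}
Let $G$ be a group of automorphisms of an affine variety $X$ generated by finitely many actions of the additive group, and let $L$ be the Lie algebra generated by their vector fields. In general $G$ and $L$ have infinite dimension. Over a finite field $\FF_q$ the group $G$ becomes a permutation group of $X(\FF_q)$.

We show that $L$ decides whether this permutation group produces expander graphs. In large characteristic, a bounded number of random elements expand on all orbits if and only if $[L,L]$ and $L$ span the same subspace at every point. This is a nonlinear counterpart, for random generators, of the perfectness criterion of \name{Salehi Golsefidy} and \name{Varj\'u}.

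For a flexible variety with simply connected smooth locus we obtain expanders on $k$-tuples of points for every $k$. On points, three random automorphisms of bounded degree suffice.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction and main results}
This section fixes the setting, states the two main theorems and compares them with earlier work. The proofs occupy Sections~\ref{orbits.sec}--\ref{flexible.sec}.

\subsection{Notation}
The field $\kk$ is algebraically closed of characteristic zero, and $X\subset\AA^M$ is an affine variety of dimension $n\geq 1$. We fix actions $u_1,\dots,u_m$ of the additive group $\Ga$ on $X$, with locally nilpotent vector fields $\xi_1,\dots,\xi_m$, and we put
\[
G:=\langle u_i(t)\mid 1\le i\le m,\ t\in\kk\rangle\subset\Aut(X),\qquad
L:=\langle \xi_1,\dots,\xi_m\rangle_{\Lie}.
\]
The push-forward of a vector field $\xi$ by $g\in G$ is written $\Ad(g)\xi$. If $\DD$ is a space of vector fields, then $\DD(x)\subset T_xX$ is the space of their values at $x$. Finally, $Y\subset X$ is a $G$-stable locally closed subvariety, for instance $X$ itself or one orbit.

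The group $G$ is \emph{algebraically generated} in the sense of \cite{AFKKZ}. \name{Kraft} and \name{Zaidenberg} \cite{KZ} asked how far $L$ controls such a group. They proved that $G$ is an algebraic group exactly when $\dim L<\infty$, and that $L(x)$ is the tangent space of the orbit $Gx$. We show that $L$ also controls a quantitative property of the action, without any assumption on $\dim L$.

\subsection{Reduction to finite fields}
Choose a finitely generated subring $R\subset\kk$ over which $X$, $Y$ and the $u_i$ are defined. A \emph{reduction} is a ring homomorphism from $R$ to a finite field $\FF_q$ or to its algebraic closure $\Fb$. The characteristic is denoted by $p$. A statement holds for \emph{almost all reductions} if there is a non-zero $c\in R$ such that it holds whenever $c$ is not sent to $0$. For $R=\ZZ$ this means: for all finite fields of large characteristic.

Each reduction gives a finite permutation group
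\[
G(q):=\langle u_i(t)\mid 1\le i\le m,\ t\in\FF_q\rangle\subset \operatorname{Sym}(X(\FF_q)).
\]
For a $G(q)$-stable set $\Omega$ let $\ell^2_0(\Omega)\subset\ell^2(\Omega)$ be the orthogonal complement of the $G(q)$-invariant functions.

\begin{defn}
A subset $\Sigma\subset G(q)$ is \emph{$\eps$-expanding on $\Omega$} if
\[
\max_{\sigma\in\Sigma}\|\sigma f-f\|\geq\eps\|f\|\quad\text{for all } f\in\ell^2_0(\Omega).
\]
\end{defn}
In this case the connected components of the Schreier graph of $\Sigma$ on $\Omega$ are the $G(q)$-orbits, and each has spectral gap at least $\eps^2/(2|\Sigma|)$.

\subsection{A criterion for expansion}
Our main result is the following.

\begin{thmA}
The following statements are equivalent.
\be
\item[(i)] $[L,L](y)=L(y)$ for all $y\in Y$.
\item[(ii)] No $G$-orbit in $Y$ carries a non-constant regular function $f$ such that $f\circ g-f$ is constant for every $g\in G$.
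\item[(iii)] For every $A>0$ there are $r\geq1$ and $\eps>0$ with the following property for almost all reductions. If the $t_{ij}\in\FF_q$ are independent and uniformly distributed, then
\[
\{u_i(t_{ij})\mid 1\le i\le m,\ 1\le j\le r\}
\]
is $\eps$-expanding on $Y(\FF_q)$ with probability at least $1-q^{-A}$.
\item[(iv)] There are $r\geq 1$ and $\eps>0$ such that, for almost all reductions, $G(q)$ contains a set of at most $r$ elements which is $\eps$-expanding on $Y(\FF_q)$.
\ee
\end{thmA}
So the only obstruction to expansion is an orbit mapping onto the affine line, with $G$ acting on the line by translations. The proof is completed in Section~\ref{criterion.sec}.

\begin{rems}
\be
\item No transitivity or primitivity is assumed. The orbits may vary in families, and they may be fibred with abelian groups acting along the fibres, as happens for tangent bundles. The constants are uniform over all orbits.
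\item If $G$ is an algebraic group acting on $X=G$ by translations, then (i) says that $G$ is perfect, and the graphs are Cayley graphs.
\item Let $R\subset\QQ$ and assume (i). Take $A=2$ and apply the Borel--Cantelli lemma. For Haar-almost every $(t_{ij})\in\widehat\ZZ^{mr}$, the single tuple $(u_i(t_{ij}))$ is then $\eps$-expanding modulo all but finitely many primes.
\ee
\end{rems}

For linear groups the subject has a long history. Following \name{Bourgain} and \name{Gamburd} \cite{BG}, \name{Salehi Golsefidy} and \name{Varj\'u} \cite{SV} proved that a finitely generated subgroup of $\GL_d(\QQ)$ expands modulo square-free integers if and only if the identity component of its Zariski closure is perfect. \name{Breuillard}, \name{Green}, \name{Guralnick} and \name{Tao} \cite{BGGT} proved that two random elements expand in finite simple groups of Lie type of bounded rank. Recent advances are due to \name{Becker--Breuillard} \cite{BB} and to \name{Sabatini} \cite{Sa}. These results concern groups whose order is at most a fixed power of the dimension of the relevant representations. In contrast, $G(q)$ is often a full alternating group on about $q^n$ points, and the degree of a word in the $u_i$ can grow exponentially with its length.

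For nonlinear actions, \name{Caprace} and \name{Kassabov} \cite{CK} obtained expanders from certain groups of tame automorphisms of $\AA^n$, $n\geq3$, by means of property~(T); see also \cite{BK}. Their conclusions are stronger than ours for these groups, since they concern explicit generators and Cayley graphs. That method does not reach a group like the free product of Section~\ref{example.subsec}.

\subsection{Flexible varieties}
The variety $X$ is \emph{flexible} if locally nilpotent vector fields span the tangent space at every smooth point. Let $\SAut(X)$ be the group generated by all $\Ga$-actions. If $X$ is irreducible and flexible and $n\geq2$, then $\SAut(X)$ is $k$-transitive on the smooth locus for every $k$, see \cite[Theorem~0.1]{AFKKZ}. We prove a quantitative form of this over finite fields. For a variety $O$ let $O^{(k)}\subset O^k$ be the set of $k$-tuples of distinct points.

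\begin{thmB}
Let $X$ be an irreducible flexible affine variety of dimension $n\geq2$ whose smooth locus $O$ is simply connected.
\be
\item For every $k$ there are $\Ga$-actions $u_1,\dots,u_m$ such that statement {\rm(iii)} of Theorem~A holds for the diagonal action on $O^{(k)}$, and $O^{(k)}(\FF_q)$ is a single $G(q)$-orbit for almost all reductions. For $k\geq6$ the expanding sets generate a group containing the alternating group of $O(\FF_q)$.
\item There are three polynomial families $g_1(t),g_2(t),g_3(t)\in\SAut(X)$, $t\in\AA^N$, and $\eps,c>0$ with the following property for almost all reductions. For independent uniform $t_1,t_2,t_3\in\FF_q^N$, the Schreier graph of $g_1(t_1),g_2(t_2),g_3(t_3)$ on $O(\FF_q)$ is connected and has spectral gap at least $\eps$, with probability at least $1-q^{-c}$.
\ee
\end{thmB}
Here $R$ is any ring of definition of all the data. The proof is in Section~\ref{flexible.sec}. Only the assertion on the alternating group uses the classification of finite simple groups.

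\subsection{The method, and what remains open}
We first show that a product of boundedly many random generators is almost uniformly distributed on each orbit (Theorem~\ref{equi.thm}). This rests on the integrality of the main term in the \name{Lang--Weil} estimate \cite{LW}, in the spirit of \cite{CDM,Ta}. Next, condition (i) produces copies of $\SL_2$ which rule out group laws, uniformly in large characteristic (Proposition~\ref{law.prop}). This yields character bounds for words of length up to a small multiple of $\log q$. The trace method, in the tradition of \cite{BS,SX}, then shows that two random elements have few almost invariant vectors. Finally we multiply independent conjugates of the corresponding spectral projections. This last step replaces the product theorems of the linear theory.

Our generators are random. We do not prove the analogue of \cite{SV} for fixed generators, a problem of the same kind as the expansion of the Markoff graphs studied in \cite{BGS}.

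\begin{que}
Let $R\subset\QQ$ and assume {\rm(i)}. Is $\{u_1(1),\dots,u_m(1)\}$ $\eps$-expanding on $Y(\FF_p)$ for some $\eps>0$ and all large $p$?
\end{que}
\begin{que}
Do two random automorphisms suffice in Theorem~B(2)?
\end{que}

\noindent{\bf Convention.} The letter $C$ and the $O$-symbols denote constants which may change from line to line and do not depend on the reduction. We may always assume that $p$, hence $q$, exceeds a given constant, and that $X$ stays reduced over $\Fb$. We use the \emph{transfer principle}: a first-order statement with parameters in $R$ which holds over $\kk$ holds over $\Fb$ for almost all reductions. We write $\PP$ and $\EE$ for probability and expectation.

\section{Orbits over finite fields}\label{orbits.sec}
\subsection{Families and their orbits}
A \emph{family} $V$ on a variety $Z$ is a morphism $\AA^N\times Z\to Z$, $(t,z)\mapsto v(t)z$, such that $v(0)=\id$ and $v(t)^{-1}=v(\sigma t)$ for some $\sigma\in\GL_N(\ZZ)$. The products of $j$ members form a family $V^j$ with parameter space $\AA^{Nj}$, and $V^j\subset V^{j+1}$. A \emph{random element} of $V^j$ is given by a uniformly distributed parameter in $\FF_q^{Nj}$.

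The next lemma is standard, cf. \cite[Section~2.1]{KZ}. It holds over any algebraically closed field.

\begin{lem}\label{orbit.lem}
Let $H$ be the group generated by $V$ and let $j_0:=\dim Z$. For each $z\in Z$ the orbit $Hz$ is irreducible, smooth and locally closed. Moreover, $V^{j_0}z$ is dense in $Hz$ and $V^{2j_0}z=Hz$.
\end{lem}
\begin{proof}
The closures of the sets $V^jz$ are irreducible and increasing. If two consecutive ones agree, they are $H$-stable. Hence $\overline{V^{j_0}z}=\overline{Hz}$. For $z'\in Hz$ the dense constructible sets $V^{j_0}z$ and $V^{j_0}z'$ meet, so $z'\in V^{2j_0}z$. The rest follows from homogeneity.
\end{proof}

Call a parameter $t$ of $V^j$ \emph{regular for $z$} if the orbit map $\AA^{Nj}\to Hz$ has surjective differential at $t$. Let $Z$ be affine and $V$ defined over $R$. In characteristic zero, $V^{j_0}$ has a regular parameter for every $z$. By transfer the same holds over $\Fb$ for almost all reductions.

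The \emph{standard family} is
\[
v(t):=u_1(t_1)\cdots u_m(t_m)\,u_m(t_{m+1})\cdots u_1(t_{2m}).
\]
It generates $G$. Except in Theorem~\ref{equi.thm}, the letter $V$ denotes this family from now on. Over $\kk$ and over $\Fb$ we put
\[
\Xi_j:=\Span\{\Ad(g)\xi_i\mid g\in V^j,\ 1\le i\le m\}.
\]
The dimension of $\Xi_j$ is bounded in terms of $j$. In characteristic zero $\bigcup_j\Xi_j=L$, see \cite[Section~2.3]{KZ}. Over $\Fb$ we define $G$ as the group generated by $V$, and $L$ as this union. Differentiating the orbit map at a regular parameter and moving back to $y$ gives, in both cases,
\begin{equation}\label{tangent.eq}
T_y\,Gy=\Xi_n(y)=L(y)\qquad\text{for all } y\in X.
\end{equation}

\subsection{Equidistribution}
\begin{thm}\label{equi.thm}
Let $V$ be a family on an affine variety $Z$, defined over $R$, and let $A>0$. There are $C$ and $J_0$ such that the following holds for almost all reductions. Let $\Omega\subset Z(\FF_q)$ be an orbit of the group generated by the $v(t)$, $t\in\FF_q^N$, and let $e$ be the dimension of the orbit over $\Fb$ containing it. Then:
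\be
\item $C^{-1}q^e\le|\Omega|\le Cq^e$.
\item If $J\geq J_0$ and $g\in V^J$ is random, then
\[
\bigl|\,|\Omega|\cdot\PP(gz=z')-1\bigr|\le q^{-A}\qquad\text{for all } z,z'\in\Omega.
\]
\ee
In particular, the operator $\EE g$ on $\ell^2(Z(\FF_q))$ is within $q^{-A}$, in norm, of the orthogonal projection onto the invariant functions.
\end{thm}
\begin{proof}
Put $K_j(z,z'):=\PP(gz=z')$ for random $g\in V^j$. This is a doubly stochastic matrix on $\Omega$, and $K_j=K_1^j$. The closure of the orbit over $\Fb$ has bounded degree, so $|\Omega|\le Cq^e$.
\ps
(a) For $V^{j_0}$, the parameters which are not regular for a given point lie in a hypersurface of bounded degree. So they have probability at most $C/q$. A parameter of a longer product is regular as soon as one block of $j_0$ factors is regular for the point to which it is applied. Hence, for $j\geq j_1:=j_0(j_0+1)$, the non-regular parameters have probability at most $Cq^{-e-1}$.

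The regular parameters sending $z$ to $z'$ form a smooth variety of pure dimension $Nj-e$, possibly empty. It is given by boundedly many equations and inequations of bounded degree. The \name{Lang--Weil} estimate \cite{LW} gives, for fixed $j\geq j_1$,
\begin{equation}\label{LW.eq}
K_j(z,z')=\bigl(\nu_j(z,z')+O(q^{-1/2})\bigr)\,q^{-e}.
\end{equation}
Here $\nu_j(z,z')$ is the number of geometrically irreducible components defined over $\FF_q$. It is a bounded integer. By smoothness it is positive if some regular parameter over $\FF_q$ sends $z$ to $z'$.
\ps
(b) Consider the connected graph on $\Omega$ which joins $z$ to each $v(t)z$. By \eqref{LW.eq} every ball of radius $j_1$ has at least $q^e/C$ points. This proves (1). By packing disjoint balls along a geodesic, it also shows that the diameter is at most a constant $j_2$.

Given $z,z'\in\Omega$, first apply a member of $V^{j_1}$ with a regular parameter in $\FF_q^{Nj_1}$, and then move to $z'$ by a member of $V^{j_2}$. This shows that $\nu_{j_3}(z,z')\geq1$ for $j_3:=j_1+j_2$. So all entries of $K:=K_{j_3}$ lie between $c/|\Omega|$ and $C/|\Omega|$, for a constant $0<c\le 1/2$.
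\ps
(c) Let $E$ be the matrix with all entries $1/|\Omega|$. Then $K=cE+(1-c)K'$, where $K'$ is doubly stochastic with entries at most $C/|\Omega|$. Therefore
\[
K^s-E=(1-c)^s(K'^s-E).
\]
Fix a constant $s$ such that all entries of this matrix are at most $q^{-e}/4$ in absolute value. By \eqref{LW.eq}, the integers $\nu_{sj_3}(z,z')$ differ from each other by at most $1/2+O(q^{-1/2})<1$. So they are all equal. Using \eqref{LW.eq} again, the entries of $K^s-E$ are $O(q^{-1/2})/|\Omega|$.

The entries of $K^{sl}-E=(K^s-E)^l$ are then at most $(Cq^{-1/2})^l/|\Omega|$ in absolute value. Multiplication by further doubly stochastic matrices preserves this bound. This gives (2), and the bound on the norm follows from Schur's test.
\end{proof}

We apply this to the diagonal action of the standard family on $X\times X$, and view $\ell^2(X(\FF_q)^2)$ as the space of operators on $\ell^2(X(\FF_q))$. For $J$ large and $g\in V^J$ random we get, for every operator $T$,
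\begin{equation}\label{design.eq}
\|\EE\,gTg^{-1}-T^\natural\|_{\HS}\le q^{-n-2}\|T\|_{\HS},
\qquad T^\natural:=\frac1{|G(q)|}\sum_{h\in G(q)}hTh^{-1}.
\end{equation}
Here $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm.

\section{Lie algebras and group laws}
\subsection{Covectors and copies of \texorpdfstring{$\SL_2$}{SL2}}
Let $O$ be a $G$-orbit. The group $G$ acts on the cotangent bundle $T^*O$. A covector $\alpha\in T_x^*O$ defines the linear form $\xi\mapsto\alpha(\xi(x))$ on $L$, which we also denote by $\alpha$. We have $(g\alpha)(\xi)=\alpha(\Ad(g^{-1})\xi)$. Sums of covectors at different points are understood as linear forms on $L$.

For $s\geq1$ we say that $\Xi_j$ is \emph{$s$-sufficient} if every sum of $s+1$ covectors of $O$ which vanishes on $\Xi_j$ also vanishes on $\Xi_{j+1}$.

\begin{lem}\label{sufficient.lem}
In any characteristic, some $\Xi_j$ is $s$-sufficient. If $\Xi_j$ is $s$-sufficient, then a sum of $s+1$ covectors which vanishes on $\Xi_j$ vanishes on $L$.
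\end{lem}
\begin{proof}
The tuples whose sum vanishes on $\Xi_j$ form a closed subset $C_j\subset(T^*O)^{s+1}$. These sets decrease, so they become stationary. We have $V C_{j+1}\subset C_j$. Thus $C_j=C_{j+1}$ implies that $C_j$ is $G$-stable, and the second claim follows.
\end{proof}

The following lemma holds over any algebraically closed field of characteristic zero, which we denote by $\kk$. Part (b) of its proof is \name{Lie}'s argument for vector fields on the line.

\begin{lem}\label{sl2.lem}
Let $O=Gy$ and assume $[L,L](y)=L(y)$. Let $S\subsetneq T_yO$ be a subspace such that $\{\xi\in L\mid\xi(y)\in S\}$ is a subalgebra. Then there are $\alpha_1,\dots,\alpha_s\in T^*O$ and a non-trivial homomorphism of algebraic groups $\rho\colon\SL_2\to\GL_s$ with the following properties.
\be
\item Each $\alpha_i$ is a $G$-translate of a covector at $y$ vanishing on $S$.
\item The $\alpha_i$ are linearly independent as forms on $L$.
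\item For each $h\in\SL_2$ there is a $g\in G$ such that $g\alpha_i=\sum_l\rho(h)_{li}\,\alpha_l$ on $L$, for all $i$.
\ee
\end{lem}
\begin{proof}
The given subalgebra is proper and of finite codimension. Let $L_0$ be a maximal proper subalgebra containing it. Then $L_0$ contains all fields of $L$ vanishing at $y$. So the forms on $L$ vanishing on $L_0$ are covectors at $y$ vanishing on $S$.

In (a) and (b) we find a space $\Lambda\subset L^*$ with a basis $\alpha_1,\dots,\alpha_s$ as in (1), such that the stabilizer of $\Lambda$ in $L$ induces a non-solvable Lie algebra on $\Lambda$.
\ps
(a) Suppose $\dim L/L_0\geq2$, and take $\Lambda:=(L/L_0)^*$. If $L_0$ induced a solvable algebra on $L/L_0$, then Lie's theorem would give $\xi\notin L_0$ with $[L_0,\xi]\subset L_0+\kk\xi$. Then $L_0+\kk\xi$ would be a subalgebra strictly between $L_0$ and $L$, a contradiction.
\ps
(b) Suppose $\dim L/L_0=1$. Some generator, say $\xi_1$, is not in $L_0$. Let $\alpha$ be the form with kernel $L_0$ and $\alpha(\xi_1)=1$. Since $L_0$ is a subalgebra,
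\[
\alpha([\eta,\zeta])=\alpha(\eta)\,\alpha([\xi_1,\zeta])-\alpha(\zeta)\,\alpha([\xi_1,\eta])\qquad(\eta,\zeta\in L).
\]
Each $\ad\xi_i$ is locally nilpotent, see \cite[Section~1.7]{KZ}. So $f_\eta(z):=\alpha(e^{z\ad\xi_1}\eta)$ is a polynomial, and the identity above gives $f_{[\eta,\zeta]}=f_\eta f_\zeta'-f_\zeta f_\eta'$. Thus $\eta\mapsto f_\eta\partial_z$ is a homomorphism $L\to\kk[z]\partial_z$ sending $\xi_1$ to $\partial_z$. Its kernel $I$ is the largest ideal contained in $L_0$. Let $\bar L$ be its image.

Bracketing with $\partial_z$ lowers a positive degree by one. The bracket of fields of degrees $a\neq b$ has degree $a+b-1$. So the set of degrees occurring in $\bar L$ is $\{0\}$, $\{0,1\}$, $\{0,1,2\}$ or $\ZZ_{\geq0}$. In the first case $[L,L]\subset L_0$, against the hypothesis. In the second and fourth cases, no element of positive degree is locally nilpotent on $\bar L$. All $\xi_i$ would then map into $\kk\partial_z$, and so would $L$, a contradiction. Hence $\bar L\simeq\mathfrak{sl}_2$.

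The ideals of $L$ are its $G$-stable subspaces, so $I=\bigcap_g\Ad(g)L_0$. Therefore $\Lambda:=(L/I)^*$ is spanned by translates of $\alpha$, and $L$ acts on it through $\mathfrak{sl}_2$.
\ps
(c) Let $H\subset\GL_s$ be the group of matrices induced on $\Lambda$ by the elements of $G$ which stabilize $\Lambda$. Put $z:=(\alpha_1,\dots,\alpha_s)\in(T^*O)^s$, and let $\Xi_j$ be $s$-sufficient. An invertible matrix $(h_{li})$ lies in $H$ if and only if there is a point $z'\in Gz$ with $z'_i=\sum_lh_{li}\alpha_l$ on $\Xi_j$ for all $i$. By Lemma~\ref{orbit.lem} this is a constructible condition. So $H$ is a closed subgroup.

Let $\xi\in L$ stabilize $\Lambda$, and let $N$ be the matrix of $\lambda\mapsto\lambda\circ\ad\xi$ on $\Lambda$. The canonical lift of $\xi$ to $(T^*O)^s$ is tangent to $Gz$, because $\xi$ is a linear combination of fields $\Ad(g)\xi_i$. So its formal integral curve $z(t)$ through $z$ lies in $(Gz)(\kk[[t]])$. On $T^*O$ the lift sends the function $\beta\mapsto\beta(\eta)$ to the function $\beta\mapsto\beta([\xi,\eta])$. Taylor's formula gives
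\[
z_i(t)=\alpha_i\circ e^{t\ad\xi}=\sum_l(e^{tN})_{li}\,\alpha_l\quad\text{on } L.
\]
Thus $e^{tN}$ satisfies the condition defining $H$ over an algebraic closure of $\kk((t))$, and $N\in\Lie H$. So $\Lie H$ is not solvable, and there is a non-trivial homomorphism $\rho\colon\SL_2\to H$.
\end{proof}

\subsection{Absence of laws in large characteristic}
The point of the next result is that $j$ and the excluded reductions do not depend on the word.

\begin{prop}\label{law.prop}
Assume condition {\rm(i)} of Theorem~A. There is a $j$ such that the following holds over $\Fb$ for almost all reductions. For every word $w\neq1$ in the free group on two letters and every $y\in Y(\Fb)$, the space $T_y\,Gy$ is spanned by the values at $y$ of the fields
\[
\Ad(h)\bigl(\Ad(w(a,b))\eta-\eta\bigr),\qquad h\in V^{3n},\quad a,b\in V^j,\quad\eta\in\Xi_j.
\]
\end{prop}
\begin{proof}
(a) Fix $j$, $w$ and $y$, and put $O:=Gy$. Let $\DD_i$ be the span of the displayed fields with $h\in V^i$, and let $\DD:=\bigcup_i\DD_i$. This is a $G$-stable subspace of $L$.

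The generic ranks of the $\DD_i$ on $O$ are non-decreasing and at most $n$. If two consecutive ranks agree, then the corresponding span over the function field of $O$ is $G$-stable. Hence $\DD_n(y_0)=\DD(y_0)$ for general $y_0\in O$. Since $y\in V^{2n}y_0$, we get $\DD_{3n}(y)=\DD(y)$. So it suffices to prove $\DD(y)=T_yO$.

For a vector field $\eta$, the field $\Ad(u_i(t))\eta$ is a polynomial in $t$ with linear coefficient $\pm[\xi_i,\eta]$. Hence every $G$-stable space of vector fields is stable under bracketing with $L$. So $L$ is a Lie algebra and $\DD$ is an ideal. The set $\{\xi\in L\mid \xi(y)\in\DD(y)\}$ is the sum of $\DD$ and the fields of $L$ vanishing at $y$. Thus it is a subalgebra.
\ps
(b) Suppose the proposition is false. Enumerate the non-zero elements $c_1,c_2,\dots$ of $R$. For each $j$ there are then a reduction $R\to\Fb_j$ not annihilating $c_1\cdots c_j$, a word $w_j\neq1$ and a point $y_j$ such that the space $S_j:=\DD(y_j)$, formed with $j$ and $w_j$, is a proper subspace of $T_{y_j}Gy_j$.

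Let $\KK$ be a non-principal ultraproduct of the $\Fb_j$. It is an algebraically closed field containing $R$. Let $y\in Y(\KK)$ and $S$ be the limits of the $y_j$ and the $S_j$. By \eqref{tangent.eq}, $S$ is a proper subspace of $T_yO$, where $O:=Gy=V^{2n}y$. Every element of $L$ over $\KK$ lies in some $\Xi_i$, so it is a limit of elements of $\Xi_i$ over the fields $\Fb_j$. By (a), the set $\{\xi\in L\mid\xi(y)\in S\}$ is a subalgebra.

Condition (i) holds over $\KK$. Indeed, by noetherianity it says that each $\xi_i$ lies pointwise in the span of a fixed finite set of iterated brackets, and this is a first-order statement over $R$. So Lemma~\ref{sl2.lem} applies and provides $\alpha_1,\dots,\alpha_s$ and $\rho$.
\ps
(c) Choose $j_1$ such that $\Xi_{j_1}$ is $s$-sufficient. By Lemma~\ref{orbit.lem}, applied to $T^*O$ and $(T^*O)^s$, all elements of $G$ needed in parts (1) and (3) of Lemma~\ref{sl2.lem} can be taken in a fixed $V^{j_2}$. Consider the following statements:
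\be
\item[$\bullet$] $\Xi_{j_1}$ is $s$-sufficient;
\item[$\bullet$] $\rho$ is a non-trivial homomorphism;
\item[$\bullet$] (1), (2) and (3) hold with $V^{j_2}$ in place of $G$ and $\Xi_{j_1}$ in place of $L$.
\ee
They are first-order statements about finitely many elements of $\KK$. By \L o\'s's theorem they hold over $\Fb_j$, for the point $y_j$ and the subspace $S_j$, for some $j\geq\max(j_1,j_2)$. We now work over this field. By Lemma~\ref{sufficient.lem} the relations in (3) hold on all of $L$.

The group $\SL_2(\FF_p(t))$ contains a non-abelian free group. So there are $h,h'\in\SL_2(\Fb_j)$ such that $w_j(h,h')$ is not central, and then $\rho(w_j(h,h'))\neq1$. Let $a,b\in V^{j_2}$ correspond to $h,h'$ as in (3), and put $\gamma:=w_j(a,b)$. Then $\gamma$ acts on the span of the $\alpha_i$ by $\rho(w_j(h,h'))$, hence non-trivially.

On the other hand, the $\alpha_i$ vanish on $\DD$ by (1). So $\alpha_i(\Ad(\gamma)\eta)=\alpha_i(\eta)$ for all $\eta\in\Xi_j$. Since the $\alpha_i$ are independent on $\Xi_{j}$, the element $\gamma$ acts trivially on their span. This is a contradiction.
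\end{proof}

\section{Characters and almost invariant vectors}\label{char.sec}
In this section we assume condition (i), and all statements are made for almost all reductions. We fix $j$ as in Proposition~\ref{law.prop}, and $J\geq j$ such that \eqref{design.eq} holds. The letters $a,b$ denote independent random elements of $V^J$.

\subsection{Character values of words}
\begin{prop}\label{char.prop}
There is a constant $D\geq1$ with the following property. Let $\Omega\subset Y(\FF_q)$ be a $G(q)$-orbit, $W\subset\ell^2(\Omega)$ a subrepresentation of dimension $d\geq1$, and $w\neq1$ a reduced word of length $\ell$. Then
\[
\frac1d\,\bigl|\EE\tr_Ww(a,b)\bigr|\le D^\ell\,(d^{-1/2}+q^{-1})^{1/(2n)}.
\]
\end{prop}
\begin{proof}
Let $h$ be a random element of $V^{3n+2j+1}$, independent of $a$ and $b$. Put $c:=h\,w(a,b)\,h^{-1}$ and $B:=\EE c$. Then $\tr_WB=\EE\tr_Ww(a,b)$. By the inequalities of Cauchy--Schwarz and Jensen,
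\begin{equation}\label{jensen.eq}
\Bigl|\frac1d\tr_WB\Bigr|^{2n}\le\frac1d\tr_W(B^*B)^n.
\end{equation}
Moreover $(B^*B)^n=\EE\,c_1^{-1}c_1'\cdots c_n^{-1}c_n'$, where the $c_i$ and $c_i'$ are independent copies of $c$.
\ps
(a) Fix $y\in\Omega$ and put $e:=\dim Gy$. The point $\psi:=c_1^{-1}c_1'\cdots c_n^{-1}c_n'\,y\in\AA^M$ is a polynomial function of all the parameters, of degree at most $\Delta:=C^\ell$. We claim that its differential has rank $e$ somewhere over $\Fb$.

Take $h=h_1\,k\,u_i(t)\,k^{-1}$ with $h_1\in V^{3n}$ and $k\in V^j$, and let only $t$ vary. Put $\eta:=\Ad(k)\xi_i$. The velocity field of $c(0)^{-1}c(t)$ at $t=0$ is
\[
\Ad(h_1)\bigl(\Ad(w(a,b)^{-1})\eta-\eta\bigr).
\]
By Proposition~\ref{law.prop}, applied to $w^{-1}$, the values at $y$ of some $n$ fields of this form span $T_yGy$. Use the corresponding parameters for $c_1,\dots,c_n$, and give each $c_i'$ the same parameter as $c_i$. At this point the image of $d\psi$ contains these $n$ values. This proves the claim.
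\ps
(b) Choose an $e\times e$ minor of $d\psi$ which is not identically zero. It has degree at most $n\Delta$. So it vanishes at a random parameter with probability at most $n\Delta/q$.

Fix $y'$ and all parameters except the $e$ parameters belonging to the minor. By B\'ezout's theorem, $\psi=y'$ has at most $\Delta^e$ solutions at which the minor is non-zero. Hence
\[
\PP(\psi=y')=K'(y,y')+K''(y,y'),
\]
where both terms are non-negative, $K'(y,y')\le\Delta^eq^{-e}$ and $\sum_{y'}K''(y,y')\le n\Delta/q$. In particular $\|K'\|_{\HS}^2\le\Delta^eq^{-e}|\Omega|\le C\Delta^n$.
\ps
(c) Let $P$ be the orthogonal projection onto $W$. Then $\|P\|_{\HS}=\sqrt d$. Since $G(q)$ is transitive on $\Omega$, the diagonal entries of $P$ are equal to $d/|\Omega|$. So all entries are at most $d/|\Omega|$ in absolute value. Therefore
\[
\tr_W(B^*B)^n\le C\Delta^{n/2}\sqrt d+d\,n\Delta/q,
\]
and the result follows from \eqref{jensen.eq}.
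\end{proof}

\subsection{Dimensions of representations}
\begin{prop}\label{dimension.prop}
There is a $0<\delta\le1$ such that every non-trivial irreducible subrepresentation $W\subset\ell^2(Y(\FF_q))$ has dimension $d\geq q^\delta$.
\end{prop}
\begin{proof}
We may assume that $W\subset\ell^2(\Omega)$ for one orbit $\Omega$.
\ps
(a) Suppose $d=1$, and let $f$ span $W$. The group $G(q)$ is generated by elements of order $p$, so the character of $W$ has order $p$. The function $f$ vanishes nowhere on $\Omega$. Hence $1,f,\dots,f^{p-1}$ span a subrepresentation of dimension $p$ on which commutators act trivially. Proposition~\ref{char.prop}, applied to the commutator word, gives $1\le D^4(2p^{-1/2})^{1/(2n)}$. This is false for large $p$.
\ps
(b) Let $d\geq2$ and put $B:=\EE\,aba^{-1}b^{-1}$. By \eqref{design.eq} and Schur's lemma, the matrix coefficients of $a$ in an orthonormal basis of $W$ satisfy
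\[
\bigl|\EE\,a_{\alpha\beta}\overline{a_{\alpha'\beta'}}-\delta_{\alpha\alpha'}\delta_{\beta\beta'}/d\bigr|\le q^{-n-2},
\]
and the same holds for $b$. Recall that $d\le Cq^n$. Averaging over $a$ with \eqref{design.eq}, and then over $b$, we get in operator norm
\[
B|_W=\frac1d\,\EE\bigl(\tr_W(b)\,b^{-1}\bigr)+O(q^{-1})=d^{-2}\id+O(q^{-1}).
\]
This is an approximate form of \name{Frobenius}' commutator formula.

The commutators of members of $V^J$ form a family defined over $R$. By Theorem~\ref{equi.thm} there is a constant $s$ such that $\|B^s-P\|\le q^{-1}$, where $P$ is the projection onto the invariants of a subgroup of $G(q)$. Thus $P|_W=d^{-2s}\id+O(q^{-1})$. The eigenvalues of $P|_W$ are $0$ or $1$, while $d^{-2s}\le1/4$. It follows that $d^{-2s}\le C/q$, and we can take $\delta:=1/(3s)$.
\end{proof}

\subsection{Two random elements}
Put $S:=\frac14(a+a^{-1}+b+b^{-1})$, acting on $\ell^2_0(Y(\FF_q))$. Let $\Pi=\Pi(a,b)$ be its spectral projection for the interval $[9/10,1]$. It preserves every subrepresentation. Since $1-S\geq1/10$ on the kernel of $\Pi$, we have
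\begin{equation}\label{slow.eq}
\|f-\Pi f\|\le10\max(\|af-f\|,\|bf-f\|)\qquad\text{for } f\in\ell^2_0(Y(\FF_q)).
\end{equation}

\begin{prop}\label{rank.prop}
There is a $0<\kappa\le1$ such that $\EE\tr_W\Pi\le q^{-\kappa}\dim W$ for every subrepresentation $W\subset\ell^2_0(Y(\FF_q))$.
\end{prop}
\begin{proof}
We may assume that $W$ is irreducible, of dimension $d\geq q^\delta$, and contained in $\ell^2(\Omega)$ for one orbit $\Omega$. Expand $S^{2\ell}$ as an average of words. By \name{Kesten}'s theorem \cite{Ke}, the proportion of words which reduce to $1$ is at most $(\sqrt3/2)^{2\ell}$. Proposition~\ref{char.prop} applies to the others. Since $\Pi\le(10/9)^{2\ell}S^{2\ell}$, we obtain
\[
\frac1d\,\EE\tr_W\Pi\le\Bigl(\frac{5\sqrt3}9\Bigr)^{2\ell}+\Bigl(\frac{10D}9\Bigr)^{2\ell}(2q^{-\delta/2})^{1/(2n)}.
\]
Take $\ell$ maximal with $(10D/9)^{2\ell}\le q^{\delta/(8n)}$. As $5\sqrt3<9$, both terms are bounded by a constant times a negative power of $q$.
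\end{proof}

\section{Proof of the criterion}\label{criterion.sec}
The implication (iii)$\Rightarrow$(iv) of Theorem~A is clear. We prove (i)$\Rightarrow$(iii), (iv)$\Rightarrow$(ii) and (ii)$\Rightarrow$(i).

\subsection{Products of spectral projections}
\begin{proof}[Proof of {\rm(i)$\Rightarrow$(iii)}]
We keep the notation of Section~\ref{char.sec}. Let $a_i,b_i,g_i$, for $1\le i\le s$, be independent random elements of $V^J$. Put
\[
\Pi_i:=g_i\,\Pi(a_i,b_i)\,g_i^{-1}.
\]
These are independent random projections on $\ell^2_0(Y(\FF_q))$.
\ps
(a) Let $T:=\EE\,\Pi(a,b)$. On an irreducible subrepresentation $W$, the operator $T^\natural$ is the scalar $\tr_WT/\dim W$. This is at most $q^{-\kappa}$ by Proposition~\ref{rank.prop}. So \eqref{design.eq} gives
\[
\|\EE\,\Pi_i\|\le q^{-\kappa}+q^{-n-2}\|T\|_{\HS}\le2q^{-\kappa}.
\]
If $Q$ is an operator independent of $\Pi_i$, then
\[
\EE\|\Pi_iQ\|_{\HS}^2=\EE\tr(Q^*\Pi_iQ)\le2q^{-\kappa}\,\EE\|Q\|_{\HS}^2.
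\]
By induction $\EE\|\Pi_s\cdots\Pi_1\|^2_{\HS}\le Cq^n(2q^{-\kappa})^s$. Fix $s>(n+A)/\kappa$. By Markov's inequality,
\begin{equation}\label{product.eq}
\|\Pi_s\cdots\Pi_1\|<1/2
\end{equation}
holds with probability at least $1-q^{-A}$.
\ps
(b) The elements $a_i,b_i,g_i$ are products of independent random elements $u_l(t)$. Each action is used $r:=6Js$ times in total. Let $\Sigma$ be the set of these $mr$ factors, and put $\eps:=1/(120mJs)$.

Suppose a unit vector $f\in\ell^2_0(Y(\FF_q))$ is moved by less than $\eps$ by every element of $\Sigma$. Then $g_ia_ig_i^{-1}$ and $g_ib_ig_i^{-1}$ move it by at most $6mJ\eps$. By \eqref{slow.eq} we have $\|f-\Pi_if\|\le1/(2s)$ for all $i$. Hence $\|f-\Pi_s\cdots\Pi_1f\|\le1/2$. This is impossible when \eqref{product.eq} holds, so in that case $\Sigma$ is $\eps$-expanding.
\end{proof}

\subsection{Translation quotients}
\begin{proof}[Proof of {\rm(iv)$\Rightarrow$(ii)}]
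Suppose an orbit $O=Gy\subset Y$ carries a function $f$ as in (ii). Then $f\circ u_i(t)=f+c_it$, where the constants $c_i$ are not all zero. Enlarge $R$ so that $O$, $y$ and $f$ are defined over it and some $c_i$ is a unit. The larger ring has reductions of arbitrarily large characteristic whose restrictions to $R$ satisfy (iv).

On the orbit $\Omega:=G(q)y$ we have $f\circ g=f+\chi(g)$, where $\chi\colon G(q)\to\FF_q$ is a surjective homomorphism. Let $g_1,\dots,g_r\in G(q)$. Apply the pigeonhole principle to the $q$ additive characters of $\FF_q$. It gives a non-trivial character $\psi$ with $|\psi(\chi(g_i))-1|\le Cq^{-1/r}$ for all $i$. The function $\psi\circ f$ lies in $\ell^2_0(\Omega)$, and each $g_i$ moves it by at most $Cq^{-1/r}$ times its norm. For large $q$ this contradicts (iv).
\end{proof}

\begin{proof}[Proof of {\rm(ii)$\Rightarrow$(i)}]
Suppose $[L,L](y)\neq L(y)$ and put $O:=Gy$. There is a non-zero linear form $\lambda$ on $L$ which vanishes on $[L,L]$ and on the fields vanishing at $y$. It is $G$-invariant, because $\Ad(g)\xi-\xi\in[L,L]$. So it vanishes on the fields vanishing at any given point of $O$. By \eqref{tangent.eq} there is a regular $1$-form $\omega$ on $O$ with $\omega(\xi)=\lambda(\xi)$ for all $\xi\in L$.

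Choose a dominant map $\varphi\colon\AA^N\to O$ of the form $t\mapsto u_{i_1}(t_1)\cdots u_{i_N}(t_N)y$. Then $\varphi^*\omega=d\ell$, where $\ell:=\sum_l\lambda(\xi_{i_l})t_l$. As the characteristic is zero, $\ell$ is algebraic over $\kk(O)$. Its normalized trace $f\in\kk(O)$ satisfies $df=\omega$. Since $O$ is smooth and $\omega$ is regular, $f$ is regular. It is not constant, and $f\circ u_i(t)=f+\lambda(\xi_i)t$. This contradicts (ii).
\end{proof}

\section{Flexible varieties}\label{flexible.sec}
\subsection{Simply connected orbits}
The idea of the following proof goes back to \name{Koll\'ar} \cite{Ko}.

\begin{lem}\label{connected.lem}
Let $O$ be a simply connected $G$-orbit defined over $R$. For almost all reductions, $O(\FF_q)$ is a single $G(q)$-orbit.
\end{lem}
\begin{proof}
(a) Let $K$ be an algebraic closure of $\kk(O)$ and let $x\in O(K)$ be the generic point. In characteristic zero, $O$ remains simply connected over $K$. Among all dominant maps
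\[
\AA^N\to O,\qquad\tau\mapsto u_{i_1}(\tau_1)\cdots u_{i_N}(\tau_N)x,
\]
choose one for which the algebraic closure $F$ of $K(O)$ in $K(\tau)$ has minimal degree $\nu$. Let $\pi\colon Z\to O$ be the normalization of $O$ in $F$, and let $D\subset O$ be its branch divisor.

Put a further factor $u_i(t)$ on the left. The field $F'$ attached to the longer map lies in $F(t)$, since $F(t)$ is algebraically closed in $K(t,\tau)$. By minimality $F'$ has degree at least $\nu$, and so $F'(t)=F(t)$. This means that the cover
\[
\AA^1\times Z\to\AA^1\times O,\qquad(t,z)\mapsto(t,u_i(t)\pi(z)),
\]
is pulled back from $O$. So its branch divisor $\{(t,u_i(t)d)\mid d\in D\}$ has the form $\AA^1\times D'$, and $D$ is stable under $u_i$. This holds for all $i$, hence $D$ is empty. By purity of the branch locus $\pi$ is \'etale, and so $\nu=1$.
\ps
(b) By (a), the map $\AA^N\times O\to O\times O$, $(\tau,x)\mapsto(x,u_{i_1}(\tau_1)\cdots u_{i_N}(\tau_N)x)$, has geometrically irreducible generic fibre. It is defined over $R$. Put $e:=\dim O$. By the Lang--Weil estimate, all but at most $Cq^{2e-1}$ pairs of points of $O(\FF_q)$ lie in a common $G(q)$-orbit. Every orbit has at least $q^e/C$ points by Theorem~\ref{equi.thm}(1). So there is only one orbit.
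\end{proof}

\begin{proof}[Proof of Theorem~B(1)]
The group $\SAut(X)$ is transitive on $O^{(2k)}$. By \cite[Section~2.1]{KZ}, applied to $X^{2k}$, finitely many $\Ga$-actions already generate a group $G$ with this property. Then $O^{(k)}$ is a $G$-orbit in $X^k$, and $G$ has a dense orbit in $O^{(k)}\times O^{(k)}$.

Let $f$ be a regular function on $O^{(k)}$ such that $f\circ g-f$ is constant for all $g\in G$. Then $f(z)-f(z')$ is $G$-invariant, hence constant, and so $f$ is constant. Thus condition (ii) holds and Theorem~A applies.

The variety $O^{(k)}$ is simply connected, because its complement in $O^k$ has codimension at least two. By Lemma~\ref{connected.lem}, $O^{(k)}(\FF_q)$ is a single orbit. An expanding set therefore generates a $k$-transitive group. A finite $6$-transitive permutation group contains the alternating group \cite{Ca}.
\end{proof}

\subsection{Three generators}
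We use the following inequality of \name{Mackey}, \name{Jordan}, \name{Chen}, \name{Farrell} and \name{Tropp} \cite[Corollary~10.3]{MJCFT}.

\begin{lem}\label{bernstein.lem}
Let $A_{xy}$, for $1\le x,y\le N$, be Hermitian $d\times d$ matrices with $\sum_{x,y}A_{xy}=0$ and $\|A_{xy}\|\le\beta$. Put $\sigma^2:=N^{-1}\|\sum_{x,y}A_{xy}^2\|$. If $g$ is a uniformly random permutation, then for $t>0$
\[
\PP\Bigl(\Bigl\|\sum_xA_{x,gx}\Bigr\|\geq t\Bigr)\le2d\exp\Bigl(\frac{-t^2}{12\sigma^2+4\sqrt2\,\beta t}\Bigr).
\]
\end{lem}

\begin{proof}[Proof of Theorem~B(2)]
Choose $G$ as in part (1) with $k=1$. Take $a,b$ and $\Pi=\Pi(a,b)$ as in Section~\ref{char.sec}, with $Y=O$. The elements $a,b$ are our first two generators. Put $N:=|O(\FF_q)|$ and $\theta:=q^{-\kappa/4}$. We regard $\Pi$ as a projection on $\ell^2(O(\FF_q))$ which kills the constants.

By Proposition~\ref{rank.prop} and Markov's inequality, $\tr\Pi\le\theta^2N$ with probability at least $1-\theta^2$. Fix such a pair $a,b$. The set $B:=\{x\mid\Pi(x,x)>\theta\}$ has at most $\theta N$ elements. Fix an integer $s_0\geq4(n+1)/\kappa$, so that $N\theta^{s_0}\le C/q$, and put $s:=400s_0$.

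In (a) and (b), $g$ is a uniformly random permutation of $O(\FF_q)$.
\ps
(a) Let $E_1$ be the event that, for every $x$, there are at most $s_0$ indices $0\le i<s$ with $g^ix\in B$. Suppose it fails at $x$. Either the points $g^ix$ are distinct, or some point of $B$ has period less than $s$. By the union bound, these two possibilities have total probability at most
\[
N2^s(2\theta)^{s_0}+s|B|/N\le C\theta.
\]
On $E_1$ we have $\sum_{i<s}\|1_B\,g^if\|^2\le s_0\|f\|^2$ for every function $f$. Hence
\begin{equation}\label{mass.eq}
\|1_Bf\|\le\tfrac1{20}\|f\|+s\|gf-f\|.
\end{equation}
\ps
(b) Let $Q$ be multiplication by $1-1_B$. Put $v_x:=\Pi Q\delta_x$, $\bar v:=N^{-1}\sum_xv_x$ and $w_x:=v_x-\bar v$. Since $\Pi$ kills the constants, $N\|\bar v\|^2=\|\Pi1_B\|^2/N\le\theta$. Moreover
\[
\|w_x\|^2\le4\theta,\qquad\sum_xw_xw_x^*\le\id,\qquad\sum_x\|w_x\|^2\le\theta^2N.
\]
Put $A_{xy}:=w_yw_x^*+w_xw_y^*$ and $H:=\sum_xA_{x,gx}$. Then
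\begin{equation}\label{H.eq}
\Pi Q(g+g^{-1})Q\Pi=H+2N\bar v\bar v^*,
\end{equation}
and $\|H\|\le 3$. We have $A_{xy}^2\le2\|w_x\|^2w_yw_y^*+2\|w_y\|^2w_xw_x^*$. So Lemma~\ref{bernstein.lem} applies with $\beta=8\theta$ and $\sigma^2\le4\theta^2$. Taking $t=\theta^{1/2}$ gives
\[
\EE\tr H^{2s_0}\le N\theta^{s_0}+CN^2\exp(-\theta^{-1/2}/C)\le C/q.
\]
\ps
(c) Now choose finitely many $\Ga$-actions which generate a group transitive on $O^{(s)}$. By Lemma~\ref{connected.lem} and Theorem~\ref{equi.thm}, a suitable power of their standard family has the following property. Its random element $g$ sends each $s$-tuple of distinct points to a uniformly distributed such tuple, up to a relative error $q^{-2ns_0-2}$. This $g$ is our third generator.

The union bound in (a) involves events which each depend on at most $s$ values of $g$. The trace $\tr H^{2s_0}$ is a sum of $N^{2s_0}$ bounded terms, each depending on at most $2s_0$ values of $g$. So both estimates remain true for the new $g$. With probability at least $1-C\theta$, the event $E_1$ holds and $\|H\|\le1/2$.
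\ps
(d) Assume this, and put $\eps_0:=1/(20(s+10))$. Suppose $f$ is a unit vector orthogonal to the constants which is moved by less than $\eps_0$ by each of $a$, $b$ and $g$. By \eqref{slow.eq} and \eqref{mass.eq}, the vector $f':=Q\Pi f$ satisfies $\|f'-f\|\le1/10$. Therefore
\[
\langle(g+g^{-1})f',f'\rangle\geq2\bigl(1-\eps_0-\tfrac15\bigr)>1.
\]
By \eqref{H.eq} the left side is at most $1/2+2\theta<1$, a contradiction. So the Schreier graph of $a,b,g$ is connected, with spectral gap at least $\eps_0^2/6$. The exceptional probability is at most $C\theta$.
\end{proof}

\subsection{An example in the plane}\label{example.subsec}
Consider the two actions
\[
u_1(t)(x,y)=(x+ty^2,y),\qquad u_2(t)(x,y)=(x,y+tx^2)
\]
studied in \cite[Section~6]{KZ}. There it is shown that $G$ is the free product of the two copies of $\Ga$, and that every algebraic subgroup of its closure is commutative. So expansion cannot come from an algebraic subgroup.

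Over any field, $G$ is transitive on $Y:=\AA^2\setminus\{0\}$. A regular function $f$ on $Y$ extends to $\AA^2$. If $f\circ g-f$ is constant, then it is zero, because $g$ fixes the origin. Thus condition (ii) holds. By Theorem~A there is an $r$ such that, in large characteristic, $r$ random shears of each of the two types turn $\FF_q^2\setminus\{0\}$ into an expander with probability at least $1-q^{-1}$.

If the second action is replaced by the translations $(x,y)\mapsto(x,y+t)$, then $G$ is transitive on $\AA^2$, but the function $y$ violates (ii). In this case no set of bounded size expands.

\end{document}
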